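# A $p$-adic Riemann–Hilbert correspondence for all local systems on smooth varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** Diao, Lan, Liu and Zhu attach a regular algebraic connection to every de Rham local system on a smooth variety over a $p$-adic field $k$. We extend their functor and their comparison isomorphism, over $B_{\rm dR}$, to all $p$-adic local systems on smooth varieties over $\bar k$. No Galois action, de Rham condition, smallness or quasi-unipotence is assumed. Over $\overline{\mathbb Q}_p$ we also show that the differential Galois group of the connection is the monodromy group of the local system.

## 1. Introduction

Let $k$ be a complete discretely valued field of characteristic $0$ with perfect residue field of characteristic $p$. Let $C$ be the completion of $\bar k$, and $\mathfrak m\subset\mathcal O_C$ the maximal ideal. Fix a compatible system of roots of unity, hence $t\in B_{\rm dR}^+$. Write $B^+=B^+_{\rm dR}\supset\bar k$, $B=B_{\rm dR}$ and $B_r=B^+/t^r$.

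Fix also an *exponential*: a homomorphism $\operatorname{Exp}:C\to1+\mathfrak m$ that splits $\log$ and equals $\exp$ on $p\mathfrak m$. One exists because $\mu_{p^\infty}$ is divisible. Our functors depend on these choices.

### Previous results

- For $U$ smooth over $k$, [DLLZ, Theorem 1.1] gives a tensor functor $D^{\rm alg}_{\rm dR}$ from de Rham local systems to filtered regular connections, with a comparison of cohomology. Their Theorem 1.9, extending [LZ], gives a logarithmic connection over $B$ for every local system *defined over $k$*. The Galois action is essential there, because it makes the Higgs field nilpotent.
- Without a Galois action, equivalences between $\mathbb B^+_{\rm dR}$-local systems and $t$-connections are known for nilpotent objects [LMNQ], and for small objects on liftable semistable models [LMNQW, CLWYZ]. Yu [Yu] matches the sheaves of local isomorphism classes and conjectures an equivalence.
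- Modulo $t$, on proper varieties without boundary, smallness was removed by Faltings [Fa] for curves and by Heuer [He] in general. The logarithmic analogue is stated as an expectation in [Sh].
- Bhatt [Bh] reports work in progress with Heuer, Petrov and Vologodsky. It sketches a $B^+$-deformation of the gerbe-twisted Simpson equivalence of Bhatt–Zhang on smooth partially proper rigid spaces.

### New results

**Theorem A.** *Let $U$ be a smooth variety over $\bar k$. There is an exact, rank-preserving tensor functor*
$$\mathrm{RH}:\{\text{lisse }\mathbb Q_p\text{-sheaves on }U\}\longrightarrow\{\text{regular integrable algebraic connections on }U_B\},$$
*compatible with pullback, with the following properties.*

1. *There are natural isomorphisms $H^i_{\text{ét}}(U,L)\otimes_{\mathbb Q_p}B\cong H^i_{\rm dR}(U_B,\mathrm{RH}(L))$.*
2. *Let $(X,D)$ be a simple normal crossings compactification. Then $\mathrm{RH}(L)$ is the restriction of $(\mathcal E,t^{-1}\nabla)$, for a natural logarithmic $t$-connection $(\mathcal E,\nabla)$ on $X_{B^+}$. The isomorphism (1) comes from $H^i_{\text{ét}}(U,L)\otimes B^+\cong H^i(X_{B^+},\mathrm{DR}(\mathcal E))$. The exponents along a component of $D$ have the form $t^{-1}\log\alpha+q$, where $\alpha$ is an eigenvalue of the local monodromy and $q\in\mathbb Q\cap[0,1)$.*
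3. *If $U$ and $L$ are defined over $k$ and $L$ is de Rham, then $\mathrm{RH}(L)=D^{\rm alg}_{\rm dR}(L)\otimes_kB$, the lattice $\mathcal E$ is $\mathrm{Fil}^0$, and (1) is the isomorphism of [DLLZ, Theorem 1.1].*
4. *Suppose $\bar k=\overline{\mathbb Q}_p$ and $U$ is connected. Let $x\in U(\bar k)$, and let $G$ be the Zariski closure of the image of $\pi_1(U,x)$ in $\mathrm{GL}(L_x)$. A natural isomorphism $\mathrm{RH}(L)_x\cong L_x\otimes B$ identifies the differential Galois group of $\mathrm{RH}(L)$ with $G_B$.*

For example, Theorem A applies to the rank one system on $\mathbb G_m$ with monodromy $1+p$, which descends to no finite extension of $k$.

We deduce Theorem A from an equivalence of categories. The terms are defined in §2, and objects for $r=\infty$ are compatible systems of objects for finite $r$.

**Theorem B.** *Let $(X,D)$ be a proper pair and $1\le r\le\infty$. There is a tensor equivalence*
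$$\Phi:\{\text{logarithmic }t\text{-connections modulo }t^r\text{ on }X_{\text{két}}\}\xrightarrow{\ \sim\ }\{\text{finite locally free }\mathbb B^+_{\rm dR}/t^r\text{-modules on }X_{\text{prokét}}\}.$$
*It is exact with exact inverse, and it commutes with pullback and with reduction in $r$. There is a natural isomorphism $R\Gamma(X_{\text{két}},\mathrm{DR}(E))\cong R\Gamma(X_{\text{prokét}},\Phi(E))$.*

To my knowledge, Theorem A is new, and so is Theorem B for $D\neq\emptyset$. For $D=\emptyset$, Theorem B may also follow from the work announced in [Bh], and I claim no priority for that case. An analytic correspondence on $U^{\rm an}$ would not by itself give Theorem A, because $p$-adic analytic connections on $U^{\rm an}$ need not be algebraic (see [DLLZ, §1]).

### Method and credit

On a toric chart, the two sides of Theorem B are related by a convergent exponential series. Changing charts requires parallel transport along a displacement for which the Taylor series diverges. We show that such a transport is determined by a branch of the exponential on the spectral variety (§5), and that properness selects a coherent system of branches (§4).

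The use of $\operatorname{Exp}$ and the local theory go back to Faltings. Twisting on the spectral variety is Heuer's idea, and §4 is close in spirit to the gerbe of Bhatt–Zhang. Overconvergent period sheaves as in §7 appear in [AGT, CLWYZ]. Trivializing bundles on a profinite cover, as in §9, is a technique of Würthen and Heuer.

## 2. Setting

A *pair* $(X,D)$ is a smooth rigid variety over a finite extension of $k$, together with a normal crossings divisor having smooth components. A morphism $f:(X',D')\to(X,D)$ must satisfy $f^{-1}D\subset D'$. Let $\nu:X_{\text{prokét}}\to X_{\text{két}}$ be the projection from the pro-Kummer étale site of $X_C$ to its Kummer étale site [DLLZ2]. Put $\Omega=\Omega^1_X(\log D)$, with total space $T^*X$.

A *chart* is an affinoid $V\in X_{\text{két}}$ with a strict map $(T_1,\dots,T_n)$ to the polydisc with its coordinate log structure. We require this map to be a composite of rational embeddings and finite étale maps, defined over a finite extension of $k$. Let $V_m$ be obtained by adjoining the $T_i^{1/m}$. Then $V_\infty=\varprojlim V_m$ is log affinoid perfectoid, with Galois group $\Gamma=\widehat{\mathbb Z}^n$ generated by $\gamma_1,\dots,\gamma_n$. In expressions such as $\gamma\cdot x$, we view $\gamma$ as a vector in $\mathbb Z_p^n$.

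A *refinement* of $V$ is a composite $V'\to V_m$ of rational embeddings and finite étale maps, with coordinates $T_i^{1/m}$. Refinements form a basis of $V_{\text{két}}$, by Abhyankar's lemma [DLLZ2, Lemma 4.2.5].

Fix $r<\infty$. All our constructions will commute with reduction in $r$. Put
$$\mathbb B=\mathbb B^+_{\rm dR}/t^r,\qquad \mathcal P=\mathrm{Fil}^0\mathcal O\mathbb B_{\rm dR,\log}/t^r,\qquad\mathcal A=\nu_*\mathcal P .$$
Let $d:\mathcal P\to\mathcal P\otimes\Omega$ be $t$ times the connection of [DLLZ]. We use the following facts. Those stated in [DLLZ] over the cyclotomic field hold over $C$ by base change.

**(P1)** If a chart $V$ has a model $V_0$ over $k'$, then $\mathcal A(V)=\mathcal O(V_0)\widehat\otimes_{k'}B_r$. On this ring $d$ has components $\delta_i=tT_i\,\partial/\partial T_i$ [DLLZ, Lemma 3.3.2].

**(P2)** Over $V_\infty$ we have $\mathcal P=\mathbb B[W_1,\dots,W_n]$, with $T_i=[T_i^\flat]\exp(tW_i)$, $dW_i=\operatorname{dlog}T_i$ and $\gamma W=W-\gamma$ [DLLZ, Corollary 2.3.17, (2.4.4), Lemma 3.4.3].

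**(P3)** Setting $W=0$ embeds $\mathcal A(V)$ in $\mathbb B(V_\infty)$, and
$$\mathbb B(V_\infty)=\widehat{\textstyle\bigoplus}_{s\in(\mathbb Q\cap[0,1))^n}\mathcal A(V)\,[T^{s\flat}].$$
The summands are $\Gamma$-stable, and $\gamma$ acts on the summand $\mathcal A(V)$ by $\exp(\gamma\cdot\delta)$ [DLLZ, Lemma 2.3.11].

**(P4)** Log affinoid perfectoid objects $Y$ form a basis of $X_{\text{prokét}}$. Finite locally free $\mathbb B$-modules on $Y$ are acyclic and correspond to finite projective $\mathbb B(Y)$-modules ([DLLZ2, Theorem 5.4.4] and induction on $r$). On a chart they therefore correspond to finite projective $\mathbb B(V_\infty)$-modules with continuous semilinear $\Gamma$-action, compatibly with cohomology.

A *point* $y$ of $Y$ is a continuous $C$-algebra map $\widehat{\mathcal O}(Y)\to C$. It induces $\mathbb B(Y)\to B_r$, so a locally free $\mathbb B$-module $M$ has a fibre $M_y$. The spectral norm of $\widehat{\mathcal O}(Y)$ is the supremum over points, since this holds at finite level and the transition maps are eventually finite and surjective. Hence:

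**(P5)** A map of finite locally free $\mathbb B$-modules is determined by its fibres.

A *(logarithmic) $t$-connection* is a finite locally free $\mathcal A$-module $E$ on $X_{\text{két}}$ with an integrable map $\nabla:E\to E\otimes\Omega$ satisfying $\nabla(fe)=f\nabla e+e\otimes df$. On a chart it has commuting components $\nabla_i$. We write $\mathrm{DR}(E)$ for its de Rham complex.

Modulo $t$, we obtain a Higgs bundle $(\bar E,\theta)$. The *spectral variety* of $E$ is the locus in $T^*X_C$ of joint eigenvalues $\xi$ of $\theta$. It is cut out by $\det(\xi-\theta)\in\operatorname{Sym}\Omega$, whose coefficients descend to $X_C$, and it is finite over $X_C$.

## 3. Local theory

Call $E$ *small* on a chart $V$ if it is free on $V$ and its eigenvalues satisfy $|\xi_i|<|p|$. Passing to $V_m$ multiplies $\nabla_i$ by $m$. So every $E$ is small on the members of a covering by refinements.

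Let $E$ be small. The $t$-adic filtration shows that $\nabla_i$ has spectral radius $<|p|$ on $E(V)$. Thus $\gamma\mapsto\exp(\gamma\cdot\nabla)$ is a continuous semilinear action on $E(V)$. Let $\mathrm{St}_V(E)$ be the $\mathbb B$-module on $V$ given by $E(V)\otimes_{\mathcal A(V)}\mathbb B(V_\infty)$. This construction commutes with refinement.

**Lemma 3.1.**

(a) *If $E$ is small, then $R\Gamma(\Gamma,E(V))\to R\Gamma(V,\mathrm{St}_VE)$ is an isomorphism. Both sides are isomorphic to $\mathrm{DR}(E)(V)$.*

(b) *$\mathrm{St}_V$ is fully faithful.*

(c) *Every finite locally free $\mathbb B$-module $M$ on $V$ is of the form $\mathrm{St}(E)$ on the members of a covering by refinements.*

*Proof.* Write $\mathbb B(V_\infty)=\mathcal A(V)\oplus K$ as in (P3).

(a) For the first claim it suffices, by dévissage, to show that $\bar E(V)\otimes K/t$ has no $\Gamma$-cohomology. Split it into $n$ pieces according to the first $i$ with $s_i\ne0$. On $\bar E(V)T^s$ we have
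$$\gamma_i-1=(\zeta-1)+\zeta(\exp\theta_i-1)$$
for a root of unity $\zeta\ne1$. Since $|\zeta-1|\ge|p|$, this operator is invertible, with inverse bounded independently of $s$. So each piece has no cohomology.

For the second claim, $R\Gamma(\Gamma,E(V))$ is the Koszul complex of the $\gamma_i-1$, and $\gamma_i-1$ is $\nabla_i$ times an invertible power series in $\nabla_i$.

(b) Apply (a) in degree $0$ to $\mathcal Hom(E,E')$.

(c) The projective module $M(V_\infty)/t$ descends to some $V_m$ [DLLZ, Appendix A.1]. After refining, we may therefore assume that $M(V_\infty)$ is free. The action is then given by a matrix cocycle $c$.

First let $r=1$. Put $A^+=\mathcal O(V)^\circ$ and $A_\infty^+=\widehat\bigoplus A^+T^s$. Choose $m$ such that $c\equiv1\pmod{p^3A_\infty^+}$ on $m\Gamma$. Write $A_\infty^+=A_m^+\oplus K_m^+$, where $A_m^+$ collects the exponents in $\frac1m\mathbb Z^n$. Then $H^1(m\Gamma,K_m^+/p^3)$ is killed by $p$, since each summand is killed by some $\zeta-1\neq0$.

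Write $c=c_0+b$ accordingly, and suppose $p^j\mid b$ with $j\ge3$. The cocycle relation makes $b$ an additive cocycle modulo $p^{j+3}$. So $b(\gamma)\equiv\gamma z-z\pmod{p^{j+2}}$ for some matrix $z$ over $p^{j-1}K_m^+$. Changing basis by $1-z$ replaces $c$ by a cocycle congruent to $c_0$ modulo $p^{j+1}$. These changes of basis converge, and in the limit $c\equiv1\pmod{p^3}$ has entries in $A_m^+$. Replace $V$ by $V_m$. Then $M/t=\mathrm{St}(\bar E)$, with $\theta_i=\log c(\gamma_i)$.

Now induct on $r$. Suppose $c=c_0+t^{r-1}b$, with $c_0$ over $\mathcal A(V)$ and $b$ over $K/t$. Then $b\,\bar c^{-1}$ is a cocycle with values in $\operatorname{End}(\bar E)\otimes K/t$. By the proof of (a) it is a coboundary, so a change of basis removes $b$.

We have obtained a free $\mathcal A(V)$-module with $\Gamma$-action, on which $\gamma_i-1$ has spectral radius at most $|p|^3$. Put $\nabla_i=\log\gamma_i$. The Leibniz rule follows by differentiating $\gamma(fe)=\gamma(f)\gamma(e)$. ∎

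**Lemma 3.2.** *If the spectral variety of $E$ misses the zero section, then $\mathrm{DR}(E)(V)$ is acyclic on every chart $V$ where $E$ is free. If the spectral variety is a disjoint union $Z'\sqcup Z''$, then $E$ splits uniquely as $E'\oplus E''$ with these spectral varieties.*

*Proof.* Modulo $t$, $\mathrm{DR}(E)(V)$ is the Koszul complex of commuting operators with no common zero. This proves the first claim.

The splitting exists modulo $t$. Lift a splitting modulo $t^{r-1}$ to a splitting of modules. The off-diagonal part of $\nabla$ is then a $1$-cocycle in the Higgs complex of $\mathcal Hom(\bar E',\bar E'')\oplus\mathcal Hom(\bar E'',\bar E')$. This complex is acyclic by the first claim, so the lift can be corrected in a unique way. ∎

## 4. Phases

Let $\pi:Z\to X_C$ be finite, and give $Z$ the pulled-back log structure. On $Z_{\text{prokét}}$ put
$$\mathfrak p=p\mathfrak m\widehat{\mathcal O}^+,\qquad\mathcal G=1+\mathfrak m\widehat{\mathcal O}^+,\qquad\mathcal H=C+\mathfrak p,\qquad\mathcal Q=\widehat{\mathcal O}/\mathcal H .$$
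The exponential extends to $\operatorname{Exp}:\mathcal H\to\mathcal G$ by $c+h\mapsto\operatorname{Exp}(c)\exp(h)$. We use two observations.

**(F1)** The sheaves $\widehat{\mathcal O}/\mathfrak p$ and $\mathcal Q$ are pulled back from $Z_{\text{ét}}$. At a geometric point with residue field $(l,l^+)$, their stalks are $l/p\mathfrak ml^+$ and $l/(C+p\mathfrak ml^+)$. In particular, they commute with pullback along finite maps.

**(F2)** For quasi-compact $V\in X_{\text{két}}$, a Kummer étale cover of $Z_V$ acquires a section after passing to a Kummer étale cover of $V$. Indeed, Abhyankar's lemma makes the cover étale, and a finite space over a strictly local base is a disjoint union of strictly local spaces. Consequently a section of $\widehat{\mathcal O}$ on $Z_Y$ is, locally on $Y$, congruent modulo $\mathfrak p$ to a function on some $Z_V$. Such a function $s$ is, locally on $V$, of the form $\log u$ with $u\in1+\mathfrak m\mathcal O^+$: take a $p^j$-th root of $\exp(p^js)$ for large $j$.

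**Lemma 4.1.** *If $X$ is proper, then $R\Gamma(Z_{\text{prokét}},\mathcal Q)=0$.*

*Proof.* We may compute on $Z_{\text{két}}$ [DLLZ2, Proposition 5.1.7]. The sheaf $\mathcal Q$ is a filtered colimit of iterated extensions of
$$\mathcal Q_1=\mathfrak m\otimes_{\mathcal O_C}\operatorname{coker}(\mathcal O_C/p\to\mathcal O^+/p).$$
For every proper rigid space $Z'$ over $C$, the map $H^i(Z'_{\text{ét}},\mathbb F_p)\otimes\mathcal O_C/p\to H^i(Z'_{\text{ét}},\mathcal O^+/p)$ is an almost isomorphism [Sc, Theorem 3.17]. This says that $R\Gamma(Z'_{\text{ét}},\mathcal Q_1)=0$.

Let $\varepsilon:Z_{\text{két}}\to Z_{\text{ét}}$ be the projection. The stalks of $R^i\varepsilon_*$ are the cohomology groups of the inertia groups [DLLZ2, §4.4], and inertia acts trivially on $\mathcal Q_1$. Hence $R^i\varepsilon_*\mathcal Q_1$ is the direct sum of the sheaves $\mathcal Q_1$ of the proper spaces $\pi^{-1}(D_{j_1}\cap\dots\cap D_{j_i})$, where $D_j$ are the components of $D_C$ and $j_1<\dots<j_i$. The Leray spectral sequence finishes the proof. ∎

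Let $\mathcal F\subset\mathcal P/t$ consist of the $f$ with $df\in\widehat{\mathcal O}\otimes\Omega$. In a chart, these are the polynomials of degree at most $1$ in $W$.

Fix $\xi\in H^0(Z,\pi^*\Omega)$; if $Z\subset T^*X_C$, we take the tautological form. A *phase* is a local section $S$ of $\pi^*\mathcal F$ with $dS=\xi$. Phases form an $\widehat{\mathcal O}$-torsor on $Z_{\text{prokét}}$. A *phase datum* is an $\mathcal H$-subtorsor, and its sections are called *admissible*. Equivalently, a phase datum is a section of the induced $\mathcal Q$-torsor. Lemma 4.1 therefore gives:

**Corollary 4.2.** *If $X$ is proper, every $(Z,\xi)$ has a unique phase datum. By uniqueness, pullbacks and sums of admissible phases are admissible, and $S=0$ is admissible when $\xi=0$.* ∎

A *lift* on $Y$ is a $\mathbb B$-algebra map $a:\mathcal P|_Y\to\mathbb B|_Y$. Over $V_\infty$ we identify it with the vector $a(W)\in\mathbb B(Y)^n$. Let $S_a=(W-a)\cdot\xi$ be the unique phase vanishing at $a$. Given a phase datum, a *frame* on $Y$ is a pair $(a,u)$, with $a$ a lift and $u\in\mathcal G(Z_Y)$, such that $S_a+\log u$ is admissible.

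**Lemma 4.3.** *For any phase datum, every chart $V$ is covered by refinements $V'$ such that $V'_\infty$ carries a frame $(0,u)$ with $u\in\mathcal O(Z_{V'})$.*

*Proof.* The admissible phases are the $S_0+s$ with $s$ in a fixed class in $\mathcal Q(Z_{V_\infty})=\varinjlim\mathcal Q(Z_{V_m})$. Apply (F2). ∎

## 5. Transport beyond the radius of convergence

Let $R=\mathbb B(Y)$, with $Y$ log affinoid perfectoid. Let $N$ be a finite free $R[W]$-module with commuting operators
$$\partial_i=\partial/\partial W_i+\Theta_i,\qquad\Theta_i\text{ a matrix over }R[tW].$$
Put $\theta_i=\Theta_i\bmod t$. The main example is $N=(E\otimes\mathcal P)(Y)$, where $Y$ lies over $V_\infty$ and $E$ is free on $V$. Indeed, by Taylor's formula $\mathcal A(V)$ maps into $R[tW]$. For $a\in R^n$, write $N(a)=N/(W-a)N$.

**Solutions at a point.** Fix a point $y$, and let $N_y=N\otimes_RB_r$. For $F\in B_r[W]$ with $dF\equiv\xi\pmod t$, where $\xi\in C^n$, put
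$$\mathrm{Sol}_F=\{n\in N_y:\ \partial_in=(\partial F/\partial W_i)\,n\text{ for all }i\}.$$
The map $\operatorname{Exp}$ lifts uniquely to a section of $\log$ on $B_r$, and extends by $\exp$ to $B_r+tB_r[W]$. If $F$ and $F'$ have the same $\xi$, multiplication by $\operatorname{Exp}(F'-F)$ identifies $\mathrm{Sol}_F$ with $\mathrm{Sol}_{F'}$. Write $ne^{-F}$ for the class of $n\in\mathrm{Sol}_F$ under these identifications. Let $\mathrm{Sol}(N_y)$ be the direct sum of the resulting modules over all $\xi$.

The $\partial_i$ act locally finitely on $N_y$. So $N_y$ is the sum of their generalized eigenspaces $N_\xi$, indexed by the joint eigenvalues $\xi$ of $\theta(y)$. Each $N_\xi$ is $W$-stable. Lift $\xi$ to $\tilde\xi\in B_r^n$. The operators $\partial_i-\tilde\xi_i$ are locally nilpotent on $N_\xi$, so Taylor's formula gives
$$N_\xi=B_r[W]\otimes_{B_r}\mathrm{Sol}_{\tilde\xi\cdot W}.$$

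For $u\in1+\mathfrak m$ put $\omega(u)=u/\operatorname{Exp}(\log u)\in\mu_{p^\infty}$. Every $a\in B_r^n$ and every function $u$ of $\xi$ with values in $1+\mathfrak m$ now give an isomorphism
$$\mathrm{ev}_{a,u}:\mathrm{Sol}(N_y)\xrightarrow{\sim}N_y(a),\qquad ne^{-F}\mapsto\omega(u(\xi))^{-1}\operatorname{Exp}(-F(a))\,n(a).$$
The construction $\mathrm{Sol}$ is exact and commutes with tensor products. It also commutes with pullback along polynomial maps that are affine modulo $t$. In particular, it does not depend on the chart.

Let $\Sigma$ be the set of pairs $(y,\xi)$ with $\xi$ a joint eigenvalue of $\theta(y)$. Write $|\cdot|_\Sigma$ for the supremum norm on $\Sigma$.

**Lemma 5.1.** *Let $a,b\in R^n$, and let $v:\Sigma\to1+\mathfrak m$ satisfy $\log v=(b-a)\cdot\xi$. Suppose some $v_0\in R[\xi_1,\dots,\xi_n]$ satisfies $|v_0-1|_\Sigma<1$ and $|v-v_0|_\Sigma<|p|$. Then there is an $R$-linear isomorphism $\tau_v:N(b)\to N(a)$ whose fibre at each $y$ is*
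$$n(b)\longmapsto\omega(v(y,\xi))\operatorname{Exp}\bigl(F(b)-F(a)\bigr)\,n(a)\qquad(n\in\mathrm{Sol}_F).$$

*Proof.* Let $N_j$ be the $R$-span of the elements $t^{\max(0,|\alpha|-j)}W^\alpha e$, where $e$ runs through the basis. The $N_j$ are $\partial$-stable Banach modules of bounded degree in $W$. Their union is $N$, and $W_iN_j\subset N_{j+1}$.

We claim that for $f\in R[\xi]$, the spectral radius of $f(\partial)$ on $N_j$ is at most $|f|_\Sigma$. Let $\chi$ be a monic lift to $R$ of the characteristic polynomial of $f(\theta)$. Its $i$-th coefficient from the top has spectral radius at most $|f|_\Sigma^i$. By Cayley–Hamilton, $\chi(f(\partial))$ lowers the degree in $W$ on $N/t$, so it is nilpotent on $N_j$. The claim follows.

Put $w=b-a$. By the claim, $v_0(\partial)-1$ is topologically nilpotent on each $N_j$, so $\log v_0(\partial)$ converges. On $\Sigma$ we have $w\cdot\xi-\log v_0=\log(v/v_0)$. Applying the claim to partial sums, we see that $w\cdot\partial-\log v_0(\partial)$ has spectral radius $<|p|$. Therefore
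$$\Psi=v_0(\partial)\exp\bigl(w\cdot\partial-\log v_0(\partial)\bigr)$$
is a well-defined automorphism of $N$.

The map $\varphi\mapsto[\varphi,W_i]$ is a continuous derivation of the closure of $R[\partial]$ in $\prod_j\operatorname{End}(N_j)$. It sends $w\cdot\partial$ to $w_i$. In the logarithmic derivative of $\Psi$, the two terms involving $v_0$ cancel, so $[\Psi,W_i]=w_i\Psi$. Thus $\Psi(W_i-b_i)=(W_i-a_i)\Psi$, and $\Psi$ induces an isomorphism $\tau_v:N(b)\to N(a)$.

At a point $y$, take $F=\tilde\xi\cdot W$. Then $\Psi$ acts on $\mathrm{Sol}_F$ by a scalar in $B_r$ with logarithm $w\cdot\tilde\xi$ and reduction $v(y,\xi)$. The only such scalar is $\omega(v(y,\xi))\operatorname{Exp}(w\cdot\tilde\xi)$. ∎

## 6. The equivalence

Let $(X,D)$ be any pair. Let $Z\subset T^*X_C$ be closed and finite over $X_C$, with a phase datum. Consider $t$-connections $E$ with spectral variety in $Z$, and put $N=E\otimes\mathcal P$.

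**Proposition 6.1.** *There is a finite locally free $\mathbb B$-module $\Phi(E)$, with identifications $\Phi(E)_y=\mathrm{Sol}(N_y)$, such that for every frame $(a,u)$ on $Y$ the maps $\mathrm{ev}_{a,u}$ come from an isomorphism $\Phi(E)|_Y\cong N(a)$. It is unique up to unique isomorphism. Every chart is covered by refinements on which $\Phi(E)\cong\mathrm{St}(E)$, functorially in $E$.*

*Proof.* Let $(a,u)$ and $(b,u')$ be frames on $Y$. Put
$$h=(S_b+\log u')-(S_a+\log u)\in\mathcal H(Z_Y),\qquad v=\frac{u'}{u\operatorname{Exp}(h)}\in\mathcal G(Z_Y).\tag{1}$$
Then $\log v=S_a-S_b=(b-a)\cdot\xi$, and pointwise $\omega(v)=\omega(u')/\omega(u)$.

The algebra $\mathcal O(Z_V)$ is generated over $\mathcal O(V)$ by the $\xi_i$. So by (F2), Lemma 5.1 applies locally on $Y$. It gives an isomorphism $\tau_v$ with $\tau_v\circ\mathrm{ev}_{b,u'}=\mathrm{ev}_{a,u}$ at every point. By (P5), these isomorphisms glue and satisfy the cocycle condition. Frames exist locally by Lemma 4.3, so the modules $N(a)$ glue to $\Phi(E)$. Uniqueness follows from (P5).

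Now refine until $E$ is free, $|\xi_i|<|p|$ on $Z$, and there is a frame $(0,u)$ as in Lemma 4.3. An element $\gamma\in\Gamma$ carries this frame to $(\gamma,u)$. In (1) we get $h=-\gamma\cdot\xi\in\mathfrak p$ and $v=\exp(\gamma\cdot\xi)$. We may take $v_0=1$, so $\Psi=\exp(\gamma\cdot\partial)$. Hence $\gamma$ acts on $E(V)\subset N(0)$ by $\exp(\gamma\cdot\nabla)$, as in the definition of $\mathrm{St}$. ∎

From now on $X$ is proper, and we use the phase data of Corollary 4.2. By uniqueness, $\Phi(E)$ does not depend on $Z$. The functor $\Phi$ is exact, because locally it is a base change. It also reflects exactness, since exactness of a sequence of $t$-connections can be tested on fibres at $C$-points.

**Tensor products and pullbacks.** The required isomorphisms are given on fibres by §5. By (P5), they satisfy all compatibilities as soon as they come from maps of sheaves. We check that they do.

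For $E_1\otimes E_2$, let $Z_3$ be the image of the sum map on $Z_1\times_XZ_2$. Choose frames $(0,u_i)$ for the $Z_i$. By Corollary 4.2, the function $h=\log u_1+\log u_2-\log u_3$ lies in $\mathcal H$ on $Z_1\times_XZ_2$. Put $v=u_1u_2/(u_3\operatorname{Exp}h)$. Apply Lemma 5.1 to the external product $N_1\boxtimes N_2$ in $2n$ variables, with $a=b=0$. It gives $\tau_v$ with $\tau_v\circ(\mathrm{ev}_{0,u_1}\otimes\mathrm{ev}_{0,u_2})=\mathrm{ev}_{0,u_3}$, as required.

For a morphism $f:X'\to X$ of proper pairs, take a frame $(a,u)$ for $E$ on $Y$, and a frame $(a',u')$ for $f^*E$ on some $Y'$ over $Y$. The map $\mathcal P_X\to\mathcal P_{X'}$ commutes with $d$, so it is affine modulo $t$. Composing it with $a'$ gives a vector $b$ over $\mathbb B(Y')$. On $Z\times_XX'$, the phases $S_{a'}+\log u'$ and $f^*(S_a+\log u)$ are both admissible. Define $h$ as their difference and $v$ as in (1). Then $\log v=(b-a)\cdot\xi$, and Lemma 5.1 over $\mathbb B(Y')$ gives the required isomorphism.

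**Full faithfulness.** Locally $\Phi\cong\mathrm{St}$, so Lemma 3.1(b) shows that $\Phi$ is bijective on $\mathcal Hom$ sheaves.

**Essential surjectivity.** Given $M$, Lemma 3.1(c) provides a covering by charts $V_\lambda$ with $M|_{V_\lambda}=\mathrm{St}_{V_\lambda}(E_\lambda)$. We first show that the spectral varieties of the $E_\lambda$ glue.

Since $E_\lambda$ is small, the coset $S_0+\mathcal H$ is $\Gamma$-stable. It defines a phase datum over $V_\lambda$. For this datum $(0,1)$ is a frame, so Proposition 6.1 produces $\mathrm{St}_{V_\lambda}(E_\lambda)=M$. Apply the last assertion of that proposition on refinements $V'$ of $V_\mu$ that map to $V_\lambda$. After refining further, we get
$$\mathrm{St}_{V'}(E_\lambda)\cong M\cong\mathrm{St}_{V'}(E_\mu).$$
So $E_\lambda\cong E_\mu$ on $V'$. Hence the characteristic polynomials glue, and they define a space $Z\subset T^*X_C$ finite over $X_C$.

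Now give $Z$ its canonical phase datum. By Proposition 6.1, $M$ is locally isomorphic to $\Phi(E_\lambda)$. Since $\Phi$ is bijective on $\mathcal Hom$ sheaves, these local preimages descend to a $t$-connection $E$ with $\Phi(E)\cong M$.

**The nilpotent case.** Suppose $\theta$ is nilpotent, and take $Z$ to be the zero section. Then $(a,1)$ is a frame for every lift $a$, and the $\partial_i$ are locally nilpotent on $N$. So $N=N^{\partial=0}\otimes_{\mathbb B}\mathcal P$, and uniqueness in Proposition 6.1 gives
$$\Phi(E)=(E\otimes\mathcal P)^{\nabla=0},\qquad E=\nu_*(\Phi(E)\otimes\mathcal P).\tag{2}$$

## 7. Cohomology

Both cohomology theories see only the part of the spectral variety $Z$ near the zero section. There we can use a period sheaf.

**Balls.** Choose a locally free $\mathcal O^+$-lattice $\Lambda\subset\Omega^\vee$; one exists by flattening on a formal model. Lifts modulo $t$ form a torsor under $\widehat{\mathcal O}\otimes\Omega^\vee$. A *ball* is a subtorsor under $\widehat{\mathcal O}^+\otimes\Lambda$. The *standard ball* of a chart is $\{|p^2W_i|\le1\}$.

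Fix a finite covering of $X$ by charts. By quasi-compactness, after scaling $\Lambda$ there is a ball $\mathcal T$ containing all their standard balls. It then contains the standard balls of all their refinements.

Locally choose coordinates $w=g(W-a)$, with $g\in\mathrm{GL}_n(\mathbb B)$, in which $\mathcal T$ is $\{|w_i|\le1\}$. Let $\mathcal P^\dagger$ be the sheaf of power series in $w$ over $\mathbb B$ that converge on some polydisc of radius $>1$. Two such coordinate systems differ by an integral affine map plus $t$ times a polynomial map, so they define the same sheaf. Termwise integration shows that $\mathrm{DR}(\mathcal P^\dagger)$ is a resolution of $\mathbb B$.

Let $Z^+\subset Z$ be the largest open subset on which $\langle\Lambda,\xi\rangle\subset\mathfrak p$ and $S_a$ is admissible for $a$ in $\mathcal T$. It contains $Z_0=Z\cap\{\xi=0\}$. Indeed, the first condition holds near $Z_0$. Given the first, the second is the vanishing of one section of $\mathcal Q$. That section vanishes on $Z_0$ by Corollary 4.2, hence near $Z_0$ by (F1).

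**The period isomorphism.** Let $E'$ be a $t$-connection on some $V\in X_{\text{két}}$, with spectral variety in $Z^+$. Let $\partial'_i$ be the operators on $E'\otimes\mathcal P$ dual to the $w_i$. By the claim in the proof of Lemma 5.1, they have spectral radius $<|p|$ on each $N_j$. So for $e$ in a basis of $E'$, the series $\sum_\alpha(-w)^\alpha\partial'^\alpha e/\alpha!$ converge in $E'\otimes\mathcal P^\dagger$. They are horizontal, and they form a basis because their matrix modulo $t$ is an exponential.

Evaluation at $a$ thus identifies the horizontal sections with $N(a)$, and the frame $(a,1)$ identifies $N(a)$ with $\Phi(E')$. On fibres, the composite matches $ne^{-F}$ with $\exp(-F)n$, for any $F$ that is affine in $w$ and has values of size $<|p|$ on the ball. Its value at any $b$ in $\mathcal T$ is $\mathrm{ev}_{b,1}(ne^{-F})$. By (P5), the identification is therefore independent of the choices. We obtain a natural horizontal isomorphism
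$$E'\otimes\mathcal P^\dagger\cong\Phi(E')\otimes\mathcal P^\dagger.\tag{3}$$

**The comparison map.** By Lemma 3.2, the stalk of $E$ at a log geometric point $\bar x$ splits into summands indexed by the points of $Z$ over $\bar x$. Let $E_!\subset E$ be the subsheaf generated by the local spectral summands with spectral variety in $Z^+$. Since $\pi$ is a closed map, the stalk of $E_!$ is the sum of the summands indexed by points of $Z^+$.

The maps (3) are compatible with inclusions of summands. They give
$$\mathrm{DR}(E)\longleftarrow\mathrm{DR}(E_!)\longrightarrow R\nu_*\bigl(\Phi(E)\otimes\mathrm{DR}(\mathcal P^\dagger)\bigr)\cong R\nu_*\Phi(E).\tag{4}$$

**Proposition 7.1.** *Both arrows in (4) are quasi-isomorphisms.*

*Proof.* We check this on stalks. Near $\bar x$ write $E=E'\oplus E''$, where $E'$ is the summand for the point $\xi=0$ (possibly zero). After shrinking, $E'\subset E_!$ and the spectral variety of $E''$ misses the zero section. All summands of $E''$ have acyclic de Rham complexes by Lemma 3.2. Also $R\nu_*\Phi(E'')=0$, by Proposition 6.1 and Lemma 3.1(a). This settles the left arrow.

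It remains to show that $\mathrm{DR}(E')(V)\to R\Gamma(V,\Phi E')$ is a quasi-isomorphism, where $V$ is a refinement of one of the fixed charts and $E'$ is free on $V$. Here $|\xi_i|<|p|^3$, and the frame $(0,1)$ gives $\Phi(E')=\mathrm{St}_V(E')$. Restriction to the standard ball is a map of resolutions of $\mathbb B$, so we may use that ball.

Let $\mathcal N$ be the module of overconvergent series in $W$ on the standard ball, with coefficients in $E'(V)$. It maps $\Gamma$-equivariantly to $(E'\otimes\mathcal P^\dagger)(V_\infty)$, where $\gamma_i$ acts on $\mathcal N$ by $\exp(-\partial/\partial W_i)$. The map in question factors as
$$\mathrm{DR}(E')(V)\to R\Gamma(\Gamma,\mathrm{DR}(\mathcal N))\to R\Gamma(V,\Phi E').$$

On $\mathcal N$, the operator $\gamma_i-1$ is $\partial/\partial W_i$ times an invertible power series in $\partial/\partial W_i$. So $R\Gamma(\Gamma,\mathcal N)=E'(V)$ by termwise integration, and the first map is a quasi-isomorphism.

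Next, $\exp(W\cdot\nabla)$ conjugates $\nabla_i+\partial/\partial W_i$ to $\partial/\partial W_i$. So $\mathrm{DR}(\mathcal N)$ is a resolution of $\exp(-W\cdot\nabla)E'(V)$. This is the module $E'(V)$ with $\gamma$ acting by $\exp(\gamma\cdot\nabla)$. The second map is therefore the quasi-isomorphism of Lemma 3.1(a). ∎

Diagram (4) is natural in $E$ and compatible with reduction in $r$, so we may pass to $R\varprojlim_r$. Enlarging the ball gives a map between the corresponding diagrams. So does a morphism $X'\to X$, once the ball on $X$ contains the image of the ball on $X'$. Hence the comparison is independent of the ball and compatible with pullback. This completes the proof of Theorem B. ∎

## 8. Proof of Theorem A, parts (1)–(3)

Choose a simple normal crossings compactification $(X,D)$ of $U$. The sheaf $L$ extends to a local system on $X_{\text{két}}$ with the same cohomology ([Hu, Theorem 3.8.1] and [DLLZ2, Corollary 6.3.4]). Let $E=(E_r)$ correspond to $L\otimes\mathbb B^+_{\rm dR}$ under Theorem B.

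**Algebraization.** Let $V\subset X_C$ be an open chart. By Abhyankar's lemma, $E_1$ comes from a vector bundle on some $V_m$. Vector bundles are acyclic on the Kummer étale site of an affinoid [DLLZ2, §4.3]. By induction, the modules $E_r(V_m)$ are therefore finite projective and compatible in $r$. So are their $\mu_m^n$-invariants $E_r(V)$, over $\mathcal A(V)$. Thus $E_r$ pushes forward to a locally free $\mathcal A$-module on $X_C^{\rm an}$, with no higher direct images.

Locally free $\mathcal A$-modules on $X_C^{\rm an}$ are equivalent to vector bundles on the scheme $X_{B_r}$, with the same cohomology. For $r=1$ this is GAGA. The general case follows by dévissage, since liftings are governed on both sides by the same groups $H^i(\mathcal End)$. A $t$-connection is a splitting of an extension of vector bundles, so it algebraizes too. Grothendieck's existence theorem now gives $(\mathcal E,\nabla)$ on $X_{B^+}$, with
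$$R\Gamma(X_{B^+},\mathrm{DR}(\mathcal E))=R\varprojlim_rR\Gamma(X_{\text{két}},\mathrm{DR}(E_r)).\tag{5}$$

Define $\mathrm{RH}(L)=(\mathcal E,t^{-1}\nabla)|_{U_B}$. This connection is regular, has the rank of $L$, and is exact in $L$.

The natural horizontal maps comparing $\mathcal E$ with tensor products and pullbacks are isomorphisms over $U_C$. Hence they are isomorphisms on a dense open subset of $U_B$. A horizontal map of connections on $U_B$ has locally constant rank, so they are isomorphisms on all of $U_B$. Any two compactifications are dominated by a third, and any morphism extends to suitable compactifications. So $\mathrm{RH}$ is a tensor functor, independent of $X$ and compatible with pullback.

**Exponents.** Let a component of $D$ be given by $T_1=0$ on $V$. Let $\chi$ be the characteristic polynomial of the logarithm of the local monodromy of $L$ along it.

Fix $r$, and cover $V_m$ by refinements $V'$, with coordinates $T^{1/m'}$, on which $L\otimes\mathbb B=\mathrm{St}(E_r)$. The element $\gamma_1^{m'}$ fixes every point $y$ of $V'_\infty$ with $T_1(y)=0$. On the fibre at $y$, it acts both by the $m'$-th power of the local monodromy and by $\exp(m'\nabla_1)$. So $\chi(\nabla_1)$ vanishes on all these fibres, and hence on $E_r(V_m)/T_1^{1/m}$.

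Since $\nabla_1T_1^{j/m}=T_1^{j/m}(\nabla_1+tj/m)$, the operator
$$\prod_{j=0}^{m-1}\chi(\nabla_1-tj/m)$$
kills $E_r(V_m)/T_1$, and therefore also $E_r(V)/T_1$. This holds for all $r$ with the same $m$. So the exponents have the form $t^{-1}\log\alpha+j/m$.

None of these is a positive integer. Indeed, $\log\alpha\in\overline{\mathbb Q}_p$ is either zero or a unit of $B^+$.

**Comparison.** The primitive comparison theorem [DLLZ2, Theorem 6.2.1], which holds over $C$, gives
$$H^i(X_{\text{két}},L)\otimes B^+\cong H^i(X_{\text{prokét}},L\otimes\mathbb B^+_{\rm dR}),$$
as in [DLLZ, Lemma 3.6.1]. By Theorem B and (5), the right side is $H^i(X_{B^+},\mathrm{DR}(\mathcal E))$. Now invert $t$. Since no exponent is a positive integer, the logarithmic de Rham complex computes $H^i_{\rm dR}(U_B,\mathrm{RH}(L))$ [De, II.3.13–3.14]. This proves (1) and (2).

**The arithmetic case.** Suppose $L$ is defined over $k$. By [DLLZ, Lemma 3.3.8], $\Gamma$ acts quasi-unipotently on a finite-level model of $L\otimes\widehat{\mathcal O}$. So $L\otimes\widehat{\mathcal O}$ is locally $\mathrm{St}$ of a nilpotent Higgs bundle, and $E_1$ is nilpotent by Lemma 3.1(b).

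By (2) and the vanishing in [DLLZ, Proposition 3.3.3], $\mathcal E$ algebraizes their $\mathrm{Fil}^0\mathcal{RH}_{\log}(L)$. Moreover $E_!=E$, and (4) factors through $\mathcal P$. So (4) is their comparison map [DLLZ, §3.6]. If $L$ is de Rham, [DLLZ, Corollary 3.4.21] identifies $\mathcal{RH}_{\log}(L)$ with $D_{\rm dR,\log}(L)\widehat\otimes_kB$ as a filtered connection. This proves (3). ∎

## 9. Proof of Theorem A, part (4)

Let $y$ be a point over $x\in U(\bar k)$. Consider compatible systems of lifts at $y$ that restrict on $\mathcal A$ to evaluation at $x$. By (P2) there is exactly one, namely
$$a_i=t^{-1}\log\bigl(T_i(x)/[T_i^\flat(y)]\bigr).$$
The map $\mathrm{ev}_{a,1}$ identifies $\Phi(E)_y$ with $E_x$ for every $t$-connection $E$, compatibly with tensor products and pullback. In particular it identifies $L_x\otimes B$ with $\mathrm{RH}(L)_x$.

By Tannaka duality, the differential Galois group $G'$ is then a closed subgroup of $G_B$. By part (1) in degree $0$, the groups $G'$ and $G_B$ have the same invariants in every representation of $G$. Applying this to the regular representation of $G/G^0$, we see that it suffices to prove $G_B^0\subset G'$. It also suffices to treat one base point, since neither group's dimension depends on $x$.

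By Chevalley's theorem, $G'$ is the stabilizer in $G_B$ of a line in $L'_x\otimes B$, for some local system $L'$ attached to a representation of $G$. This line is the fibre of a rank one subconnection $\mathcal L\subset\mathrm{RH}(L')$. We must show that an open subgroup of $\pi_1(U,x)$ stabilizes $\mathcal L_x$.

By the Lefschetz theorem we may replace $U$ by a smooth curve whose fundamental group surjects onto $\pi_1(U)$. We may then shrink it and pass to a finite cover, so that $m=1$ works for $L'$ in §8. Let $X$ be the compactified curve, and let $\mathcal E$ be the bundle attached to $L'$.

*Step 1: the line bundle has degree zero.* Let $\mathcal L^+\subset\mathcal E$ be the saturation of $\mathcal L$. It is reflexive of rank one on the regular scheme $X_{B^+}$, hence invertible, and it is $\nabla$-stable. Since $m=1$, the residues of $\nabla$ on $\mathcal L^+$ are among the numbers $\log\alpha\in\overline{\mathbb Q}_p$. By the residue theorem their sum is $-t\deg\mathcal L^+$. Therefore $\deg\mathcal L^+=0$.

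*Step 2: a power comes from a $\mathcal G$-torsor.* Let $J$ be the Jacobian of $X$. The line bundles with transition functions in $1+\mathfrak m\mathcal O^+$ contain an open subgroup of $J(C)$. To see this, normalize the transition functions of the Poincaré bundle to be $1$ on $X\times\{0\}$. The quotient of $J(C)$ by an open subgroup is torsion, because $J(C)$ contains the union of the compact groups $J(k')$, for $k'/\mathbb Q_p$ finite, as a dense subgroup. So $(\mathcal L^+/t)^{\otimes j}$ comes from a $\mathcal G$-torsor for some $j\geq1$.

Put $M=\Phi((\mathcal L^+)^{\otimes j})$. In rank one and modulo $t$, the gluing map $\tau_v$ is multiplication by $v\in\mathcal G$. Hence $M/t$ also comes from a $\mathcal G$-torsor.

*Step 3: trivialization on the universal cover.* Let $\widetilde X\in X_{\text{prokét}}$ be the limit of the compactifications of the connected pointed finite étale covers of $U$. For all $i$, we have $H^0(\widetilde X,\mathbb Z/p^i)=\mathbb Z/p^i$ and $H^1(\widetilde X,\mathbb Z/p^i)=0$. The primitive comparison theorem on the finite covers then gives
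$$H^0(\widetilde X,\widehat{\mathcal O})=C,\qquad H^1(\widetilde X,\widehat{\mathcal O})=0 .$$
From the exact sequence $1\to\mu_{p^\infty}\to\mathcal G\to\widehat{\mathcal O}\to0$ we get $H^1(\widetilde X,\mathcal G)=0$. So $M/t$ is trivial on $\widetilde X$. A generator lifts to $M$, because $H^1(\widetilde X,\widehat{\mathcal O})=0$.

Thus $H^0(\widetilde X,M)$ is free of rank one over $B^+$, and it generates $M$. It maps $\pi_1$-equivariantly to
$$H^0(\widetilde X,L'^{\otimes j}\otimes\mathbb B^+_{\rm dR})=L'^{\otimes j}_x\otimes B^+ .$$
Evaluating at $y$ shows that its image spans the line $\mathcal L_x^{\otimes j}$ over $B$. This line is therefore $\pi_1$-stable, and so is $\mathcal L_x$. ∎
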